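\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\fp}{\operatorname{FP}}
\newcommand{\fl}{\operatorname{FL}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\lhf}{{\scriptstyle\mathbf{LH}}\mathfrak F}
\newcommand{\CC}{\mathcal C}
\newcommand{\wh}{\widehat}

\title{Unbounded torsion in groups of type FP over a field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20J05, 20F65, 57M07}
\keywords{cohomology of groups, finitary functors, finiteness conditions, Euler characteristics.}

\begin{document}

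\begin{abstract}
Kropholler proved that an $\lhf$-group with infinitely many finitary cohomology functors has a bound on the orders of its finite subgroups. We show that this fails over every field. In particular, there is a group of type $\fp$ and cohomological dimension two over $\Q$, with a finite dimensional classifying space for proper actions, which contains every countable locally finite group. More generally, we determine the subgroups of groups of type $\fp$ over a field: they are exactly the countable groups of finite cohomological dimension over that field. We also disprove the conjecture of Chatterji and Mislin, going back to Brown, that the complete Euler characteristic of a group of type $\fp$ over $\mathbb C$ is computed by its centralizers. All these results come from one construction, a finite aspherical complex whose regular covers reproduce the homology of every countable free action of a given dimension.
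\end{abstract}

\maketitle

\section*{Organizational Statement}

Section 2 states the results and deduces them from Theorem \ref{universal}. That theorem is proved in Sections 3 and 4. Apart from standard material, the proof uses the finite form of the Kan--Thurston theorem and, for the sharp bound in dimension two only, Sapir's aspherical Higman embedding. Section 5 describes related work and the questions which are left open.

\section{Introduction}

Let $k$ be a non-zero commutative ring. A group $G$ has type $\fp$ over $k$ if the trivial module $k$ has a finite resolution by finitely generated projective $kG$-modules. It has type $\fl$ over $k$ if these modules can be taken to be free. By Brown's criterion \cite{Brown75}, type $\fp$ is equivalent to two conditions: $\cd_kG$ is finite, and every functor $H^i(G,-)$ on $kG$-modules is \emph{finitary}, meaning that it commutes with filtered colimits. When no ring is named we mean $\Z$.

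Over $\Z$, finitary cohomology restricts torsion. Kropholler showed in \cite{K93} that the finite subgroups of a group of type $\fp_\infty$ and finite rational cohomological dimension have bounded order. Leary and Nucinkis \cite{LN01} showed that type $\fp_n$ with $n=\cd_\Q G$ suffices. In \cite[Theorem 2.1]{K12} the same bound is obtained for every group in the class $\lhf$ with infinitely many finitary cohomology functors. This class contains all groups $G$ which have a finite dimensional model for $\underline EG$, the classifying space for proper actions.

Each of these theorems has an integral hypothesis, and Section 4 of \cite{K12} draws attention to how much less is known over $\F_p$. The basic question is whether finiteness over a field already bounds torsion. The standard examples do not decide it. Houghton's groups have unbounded torsion but are not of type $\fp$ over $\Q$. Thompson's groups $T$ and $V$ have infinite dimension and lie outside $\lhf$. The groups of \cite{LN03,Leary05} have infinitely many conjugacy classes of finite subgroups, but these have bounded order.

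We shall detect finiteness conditions by the following observation, which is immediate from the cellular chain complex.

\begin{lemma}\label{detect}
Let $\wh Z$ be a connected regular cover of a finite complex $Z$, with deck group $G$.
\begin{enumerate}
\item If $\wh Z$ is $k$-acyclic, then $G$ is of type $\fl$ over $k$ and $\cd_kG\le\dim Z$.
\item If $\widetilde H_i(\wh Z;\Z)=0$ for all $i<n$, then $G$ is of type $\fp_n$.
\end{enumerate}
\end{lemma}

\section{Main Theorems}

\begin{theorem}\label{torsion}
Let $k$ be a subring of $\Q$ and let $n\ge1$. Let $\Lambda$ be a countable locally finite group, the orders of whose elements are invertible in $k$. Then $\Lambda$ embeds in a group $G$ such that
\begin{enumerate}
\item $G$ is of type $\fl$ over $k$;
\item $G$ is of type $\fp_n$ over $\Z$;
\item there is a finite dimensional model for $\underline EG$.
\end{enumerate}
When $n=1$ we may also arrange that $\cd_kG\le2$.
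\end{theorem}

For $k=\Q$ we can take $\Lambda$ to be Hall's universal group \cite{Hall}, so that $G$ contains every countable locally finite group. For $k=\Z_{(p)}$ we can take the direct sum of all finite $p'$-groups, and then $G$ is of type $\fl$ over both $\Q$ and $\F_p$. So over every field there is an $\lhf$-group with unbounded torsion all of whose cohomology functors are finitary.

The theorem is sharp in two respects. A finitely generated group of dimension at most one over $k$ is virtually free \cite{Dunwoody}, so dimension two is the least possible. Also, $\fp_n$ cannot be replaced by $\fp_\infty$ in (2), by \cite{K93}.

Theorem \ref{torsion} is an instance of a general fact. Subgroups of groups of type $\fp$ satisfy no restrictions beyond the two obvious ones.

\begin{theorem}\label{embed}
Let $k$ be a field, a subring of $\Q$, or a ring $\Z/m$. A group $\Lambda$ embeds in a group of type $\fp$ over $k$ if and only if it is countable and $\cd_k\Lambda<\infty$. If $\Lambda$ is countable and $\cd_k\Lambda\le2$, then it embeds in a group $G$ of type $\fl$ over $k$ with $\cd_kG\le2$.
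\end{theorem}

A group $G$ of type $\fp$ over $\mathbb C$ has a \emph{complete Euler characteristic} $E(G)$. This is the class function on $G$ given by the alternating sum of the Hattori--Stallings ranks of the modules in a finite projective resolution of $\mathbb C$. Brown \cite{Brown82} proposed that, under suitable finiteness hypotheses, its value at an element of finite order is the Euler characteristic of the centralizer, and he proved this in many cases. Chatterji and Mislin \cite{CM} conjectured that
\begin{equation}\label{conj}
E(G)(s)=\chi^{(2)}(C_G(s))\qquad\text{for all }s\in G
\end{equation}
whenever $G$ is of type $\fp$ over $\mathbb C$ and the centralizers of its elements of finite order have finite $L^2$-Betti numbers.

\begin{theorem}\label{euler}
Every non-trivial finite group $\Lambda$ embeds in a group $G$ of type $\fl$ over $\Q$, with $\cd_\Q G\le2$, in which every non-trivial element of finite order has finite centralizer. This group satisfies the hypotheses of the conjecture, and \eqref{conj} fails at every non-trivial element of $\Lambda$.
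\end{theorem}

The three theorems follow from the next one. In it the complex $Z_d$ is chosen before the group $\Lambda$.

\begin{theorem}\label{universal}
For each $d\ge2$ there is a finite aspherical complex $Z_d$, with $\dim Z_2=2$, which has the following property. Let $\Lambda$ act freely on a connected countable CW-complex $\wh K$ of dimension at most $d$. Then $Z_d$ has a connected regular cover $\wh Z$, whose deck group $G$ contains $\Lambda$, such that
\begin{enumerate}
\item $\widetilde H_*(\wh Z;k)\cong kG\otimes_{k\Lambda}\widetilde H_*(\wh K;k)$ for every commutative ring $k$;
\item every finite subgroup of $G$ is conjugate into $\Lambda$, and $C_G(s)=C_\Lambda(s)$ for every non-trivial $s\in\Lambda$ of finite order;
\item if $\underline E\Lambda$ has a finite dimensional model, then so has $\underline EG$.
\end{enumerate}
\end{theorem}

We first derive the consequences. The required actions are supplied by an Eilenberg swindle.

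\begin{lemma}\label{swindle}
Let $k$ be a subring of $\Q$ or a ring $\Z/m$, and let $d\ge2$. A countable group $\Lambda$ with $\cd_k\Lambda\le d$ acts freely on a countable $d$-dimensional complex which is $(d-2)$-connected and $k$-acyclic.
\end{lemma}

\begin{proof}
Let $Y$ be the $(d-1)$-skeleton of a countable model for $E\Lambda$. Then $H_{d-1}(Y;k)$ is a countably generated projective $k\Lambda$-module. Wedge a countable infinity of free orbits of $(d-1)$-spheres onto $Y$. The module $H_{d-1}(Y;k)=H_{d-1}(Y;\Z)\otimes k$ is now free. Choose a basis. After multiplication by a unit of $k$, each basis element is the image of an integral class. By the Hurewicz theorem it is represented by a map $S^{d-1}\to Y$. Attach a free orbit of $d$-cells along each of these maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
A countable locally finite group acts on a tree with finite stabilizers. So $\underline E\Lambda$ has a model of dimension at most one, and $\cd_k\Lambda\le1$. Apply Theorem \ref{universal} to the complex of Lemma \ref{swindle} with $d=n+1$. The cover $\wh Z$ is $k$-acyclic, and its reduced integral homology vanishes below degree $n$. Lemma \ref{detect} gives (1), (2) and the final assertion, and (3) is Theorem \ref{universal}(3).
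\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
A group of type $\fp$ over $k$ is finitely generated and has finite dimension over $k$, so the conditions are necessary. Cohomological dimension over a field is the same as over its prime field, so for the converse we may assume that $k\subseteq\Q$ or $k=\Z/m$. Now combine Lemma \ref{swindle}, Theorem \ref{universal} and Lemma \ref{detect}, with $d=\max(2,\cd_k\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
Apply Lemma \ref{swindle} and Theorem \ref{universal} with $k=\Q$ and $d=2$. The group $G$ is of type $\fl$ over $\Q$, and so has finite $L^2$-Betti numbers. By Theorem \ref{universal}(2), all its other elements of finite order than the identity have finite centralizers. The Hattori--Stallings rank of a free module is supported at the identity. Hence, for $1\ne s\in\Lambda$,
$$E(G)(s)=0,\qquad\text{whereas}\qquad\chi^{(2)}(C_G(s))=1/|C_\Lambda(s)|.\qedhere$$
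\end{proof}

The proof of Theorem \ref{universal} has two steps. First we build a complex $U$, with a cocompact action of a free abelian group, whose covers reproduce every $\wh K$. These covers are not required to be compatible with the action. Then we enlarge $U$ to a complex of finite homotopy type by a sequence of amalgamations. Each amalgamation uses the action only on a part of $U$ which is too small to be affected by the choice of cover.

\section{General behaviour of regular covers under gluing}

\begin{definition}\label{marked}\rm
A \emph{marked complex} $(X,G)$ is a connected CW-complex $X$ with an epimorphism $\pi_1X\to G$. We write $\wh X$ for the corresponding cover. A connected subcomplex $B$ inherits a marking by the image $G_B$ of $\pi_1B$, and the components of its preimage in $\wh X$ are copies of $\wh B$. We call $B$ \emph{good} if $\wh B$ is acyclic over $\Z$. We call it \emph{very good} if $\wh B$ is contractible, that is, if $B$ is aspherical and $\pi_1B\to G$ is injective.

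We say that $(X',G')$ \emph{envelops} $(X,G)$ if $G\le G'$ and conclusions (1)--(3) of Theorem \ref{universal} hold with $\wh X',G'$ in place of $\wh Z,G$ and with $\wh X,G$ in place of $\wh K,\Lambda$.
\end{definition}

Enveloping is transitive and is unaffected by homotopy equivalences. As a first example, suppose that $X'$ is connected and is obtained from $X$ by adding vertices and edges. Then $\pi_1X'=\pi_1X*F$ with $F=\pi_1(X'/X)$ free, and $(X',G*F)$ envelops $(X,G)$. We call this the \emph{free marking} of $X'$. The composite $\pi_1X'\to G*F\to F$ is the map induced by collapsing $X$.

\begin{lemma}\label{glue}
Let $B$ be a good subcomplex of $(X,G)$. Let $(W,H)$ be a marked complex which contains $B$ and induces the same marking on it, and suppose that $\wh W$ is acyclic. Mark $X'=X\cup_BW$ by $G'=G*_{G_B}H$. Then
\begin{enumerate}
\item inclusion induces $kG'\otimes_{kG}\widetilde H_*(\wh X;k)\cong\widetilde H_*(\wh X';k)$ for every $k$;
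\item good subcomplexes of $X$ are good in $X'$;
\item if $C$ is good in $X$ and contains $B$, then $C\cup W$ is good in $X'$.
\end{enumerate}
If $B$ is very good and $\wh W$ is contractible, then (2) and (3) also hold for very good subcomplexes.
\end{lemma}

\begin{proof}
The cover $\wh X'$ is a tree of spaces over the Bass--Serre tree of $G'$. Its vertex spaces are copies of $\wh X$ and $\wh W$, and its edge spaces are copies of $\wh B$. The Mayer--Vietoris sequence gives (1). If all these spaces are contractible, then so is $\wh X'$. Part (2) holds because $G\to G'$ is injective.

For (3), the image of $\pi_1(C\cup W)$ in $G'$ is generated by $G_C$ and $H$. Since $G_B\le G_C$, the normal form theorem identifies it with $G_C*_{G_B}H$. So the induced marking of $C\cup W$ is the one obtained by applying the construction to $(C,G_C)$. The first paragraph, with $C$ in place of $X$, completes the proof.
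\end{proof}

We shall apply this repeatedly, in the following situation. Let $(X,G)$ be a marked complex and let $\Pi$ be a countable poset whose chains have bounded length. Let $X_\pi$, for $\pi\in\Pi$, be connected subcomplexes of $X$ with $X_\rho\subseteq X_\pi$ whenever $\rho<\pi$. Form a complex $X'$ by attaching complexes $W_\pi$ of bounded dimension, in order of the height of $\pi$, where $W_\pi$ is attached along
$$B_\pi=X_\pi\cup\bigcup_{\rho<\pi}W_\rho\ \subseteq\ W_\pi .$$

\begin{lemma}\label{assemble}
The complex $X'$ has a marking which envelops $(X,G)$ in each of the following cases.
\begin{enumerate}
\item[(a)] Each $X_\pi$ is good, and every marking of $B_\pi$ with acyclic cover is induced by a marking of $W_\pi$ with acyclic cover.
\item[(b)] Each $X_\pi$ is very good, and whenever $B_\pi$ is aspherical, $W_\pi$ is aspherical and $\pi_1B_\pi\to\pi_1W_\pi$ is injective.
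\end{enumerate}
In case (b) every $B_\pi$ is aspherical, and if $\wh X$ is contractible then so is $\wh X'$.
\end{lemma}

\begin{proof}
We treat (a). For (b), read ``very good'' for ``good''. Well-order $\Pi$ compatibly with height and attach the $W_\pi$ one at a time. We claim that when the elements of an initial segment $I$ have been dealt with, the subcomplex
$$C_\pi=X_\pi\cup\bigcup_{\rho\in I,\ \rho<\pi}W_\rho$$
is good for every $\pi\notin I$.

This is true at the start and is preserved by increasing unions. If $\rho$ is the next element, then $B_\rho=C_\rho$ is good, so the hypothesis allows us to attach $W_\rho$ as in Lemma \ref{glue}. For $\pi>\rho$ we have $B_\rho\subseteq C_\pi$, and the claim is preserved by part (3) of that lemma. For all other $\pi$ it is preserved by part (2). This proves the claim.

Part (1) of the lemma passes to increasing unions and gives the required homology. For the assertion about contractibility in case (b), carry the very good subcomplex $X$ through the same induction.

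The groups which mark the $W_\pi$ act freely on acyclic complexes of bounded dimension. They are therefore torsion-free and of bounded geometric dimension. Attaching all the $W_\pi$ of a given height replaces the current group by the fundamental group of a star-shaped graph of groups, with the current group at the centre and groups of this kind at the leaves. A non-trivial finite subgroup fixes exactly one vertex of the Bass--Serre tree. That vertex lies over the centre and is fixed by the centralizer of the subgroup. Also, if the vertex groups of a graph of groups have models for $\underline E$ of bounded dimension, then its fundamental group has a finite dimensional model; see \cite{Lueck}. There are only finitely many heights, so conclusions (2) and (3) of Theorem \ref{universal} follow.
\end{proof}

\section{Construction of the complex}

\subsection{Acyclic substitutes for cones}
We use the following form of the Kan--Thurston theorem \cite{Maunder,Leary13}. For every pair $(X,Y)$ of finite connected simplicial complexes, there is a pair $(TX,TY)$ of finite aspherical complexes, with $\pi_1TY\to\pi_1TX$ injective, and a map of pairs $(TX,TY)\to(X,Y)$ which induces isomorphisms on the integral homology of both members.

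\begin{lemma}\label{switch}
Every finite connected simplicial complex $Y$ is a full subcomplex of a finite acyclic simplicial complex $W$ such that
\begin{enumerate}
\item every marking of $Y$ with acyclic cover is induced by a marking of $W$ with acyclic cover;
\item if $Y$ is aspherical, then $W$ is aspherical and $\pi_1Y\to\pi_1W$ is injective.
\end{enumerate}
If $Y$ is a circle, then $W$ can be taken to be two-dimensional.
\end{lemma}

\begin{proof}
Apply the theorem just quoted to the cone on $Y$. We obtain a $\pi_1$-injective inclusion $i\colon S\to C$ of finite aspherical complexes, with $C$ acyclic, and a homology equivalence $f\colon S\to Y$. Let $W$ be the double mapping cylinder of
$$Y\times C\xleftarrow{\ (f,i)\ }S\xrightarrow{\ \ i\ \ }C,$$
and identify $Y$ with a slice $Y\times\{c\}$. The map $(f,i)$ is a homology equivalence, so $W$ has the homology of $C$ and is acyclic.

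Given a marking of $Y$ by $\Gamma$ with acyclic cover, mark $Y\times C$ by $\Gamma\times\pi_1C$. The corresponding cover is acyclic, and $\pi_1S$ injects into this group through the second factor. By Lemma \ref{glue}, the marking of $W$ by $(\Gamma\times\pi_1C)*_{\pi_1S}\pi_1C$ has acyclic cover. This cover is contractible if $\wh Y$ is. That proves (1) and (2). Finally, replace $W$ by a finite simplicial complex which is homotopy equivalent to it relative to $Y$ and in which $Y$ is full.

For a circle, the only marking with acyclic cover is the one by $\Z$. Here we may instead use the mapping cylinder of an essential loop in a finite, acyclic, aspherical, non-contractible $2$-complex. The presentation complex of Higman's four-generator group is such a complex \cite{DV}.
\end{proof}

\subsection{A periodic complex}
Fix $d\ge2$. Let $J$ be the join of $d+1$ copies of the discrete set $\Z$. The group $A=\Z^{d+1}$ acts on $J$ by translating the factors, and the quotient is a $d$-simplex. Let $R$ and $\bar R$ be the barycentric subdivisions of $J$ and of this simplex. The simplices of $R$ over a given simplex of $\bar R$ form one $A$-orbit.

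Define a finite acyclic complex $\CC(\sigma)$ for each simplex $\sigma$ of $\bar R$, by induction on dimension. If $\dim\sigma\le1$, put $\CC(\sigma)=\sigma$. Otherwise let $\CC(\sigma)$ be the complex $W$ given by Lemma \ref{switch} for
$$Y=\CC(\partial\sigma)=\bigcup_{\tau\subsetneq\sigma}\CC(\tau).$$
When $d=2$ we make the two-dimensional choice.

For a simplex $\sigma$ of $R$, let $\CC(\sigma)$ be a copy of the complex attached to its image in $\bar R$. Gluing these along faces gives a complex $\CC(L)$ for each subcomplex $L$ of $R$. Put $U=\CC(R)$ and $\bar U=\CC(\bar R)$. The group $A$ acts on $U$, and the quotient map $q\colon U\to\bar U$ has the following property.
\begin{itemize}
\item[$(*)$] The map $q$ is simplicial and injective on each closed simplex, the complex $\bar U$ is finite, and the simplices over a given simplex of $\bar U$ form one $A$-orbit.
\end{itemize}

There is a map $U\to R$ which is the identity on the $1$-skeleton $R^{(1)}$ and carries each $\CC(\sigma)$ into $\sigma$. Since the $\CC(\sigma)$ are acyclic, every cover of a subcomplex $L$ pulls back to a cover of $\CC(L)$ with the same homology.

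\begin{proposition}\label{periodic}
Every countable marked complex $(K,\Lambda)$ of dimension at most $d$ is enveloped by a marking of $U$. Moreover $U$ is aspherical.
\end{proposition}

\begin{proof}
Up to homotopy, $K$ is a countable simplicial complex of dimension at most $d$. Its barycentric subdivision embeds in $J$, by sending the barycentres of the $i$-simplices injectively into the $i$th factor. After one more subdivision we may therefore assume that $K$ is a full subcomplex of $R$.

Give $L=K\cup R^{(1)}$ the free marking, by $\Lambda*F$, and pull this back to $X=\CC(L)$. Then $(X,\Lambda*F)$ envelops $(K,\Lambda)$.

Let $\Pi$ be the poset of simplices of $R$ which have dimension at least two and do not lie in $K$. For $\sigma\in\Pi$ put
$$L_\sigma=(K\cap\sigma)\cup\sigma^{(1)},\qquad X_\sigma=\CC(L_\sigma).$$
As $K$ is full, $K\cap\sigma$ is a face of $\sigma$ or is empty. Collapsing this face, if there is one, is a homotopy equivalence from $L_\sigma$ to a subgraph of the graph $L/K$. Hence $L_\sigma$ is aspherical and $\pi_1L_\sigma$ injects into $F=\pi_1(L/K)$. It follows that $L_\sigma$ is very good in $L$, and so $X_\sigma$ is good in $X$.

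The complex $U$ is obtained from $X$ by attaching $W_\sigma=\CC(\sigma)$, for $\sigma\in\Pi$, along
$$\CC(\partial\sigma)=X_\sigma\cup\bigcup_{\tau\in\Pi,\ \tau\subsetneq\sigma}W_\tau .$$
Lemma \ref{switch}(1) shows that Lemma \ref{assemble}(a) applies, and the first assertion follows.

For the second, take $K$ to be a vertex. Then $X=R^{(1)}$ is a graph marked by its fundamental group, and Lemma \ref{switch}(2) shows that Lemma \ref{assemble}(b) applies.
\end{proof}

\subsection{A finite complex}

\begin{proposition}\label{finite}
There is a finite aspherical complex $Z$ such that every marking of $U$ is enveloped by a marking of $Z$. When $d=2$ we may take $\dim Z=2$.
\end{proposition}

\begin{proof}
Replace $U$ and $\bar U$ by their barycentric subdivisions. Property $(*)$ is preserved. For a simplex $P$ of $\bar U$, let $U_P$ be the preimage of the closed simplex $P$.

\emph{Step 1: the components of $U_P$ are contractible.}
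The simplex $P$ is a chain $\kappa_0\subset\dots\subset\kappa_j$ of simplices of the unsubdivided complex. The vertices of $U_P$ are the unsubdivided simplices of $U$ which lie over members of this chain. By $(*)$, each of them has exactly one face over $\kappa_0$, and adjacent vertices have the same such face. So each component of $U_P$ is a cone, with apex over $\kappa_0$.

\emph{Step 2: identifying the vertices.}
Let $V$ and $V_P$ be the vertex sets of $U$ and $U_P$. Put
$$X=U/V,\qquad X_P=U_P/V_P\subseteq X.$$
Write $\mathrm cV$ for the cone on $V$, so that $X\simeq U\cup\mathrm cV$. Any marking of $U$ gives a free marking of $X$ which envelops it. We claim that each $X_P$ is then very good.

By Step 1, the complex $X_P\simeq U_P\cup\mathrm cV_P$ is homotopy equivalent to the graph obtained by collapsing each component of $U_P$ to a point. The natural map from this graph to the graph $(U\cup\mathrm cV)/U$ is injective on edges. It is therefore an immersion, and so it is injective on fundamental groups. The fundamental group of the second graph is a quotient of the group which marks $X$. This proves the claim.

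\emph{Step 3: the enlargement.}
For an $A$-complex $B$ write $B_{hA}=B\times_A\R^{d+1}$. This is a bundle over the torus $\mathbb T=\R^{d+1}/A$ with fibre $B$, and we identify $B$ with the fibre over $0$. As $A$ is abelian, the formula $a[b,x]=[ab,x]$ extends the action of $A$ from $B$ to $B_{hA}$.

Let $\Pi$ be the poset of simplices of $\bar U$ of positive dimension. Define $A$-complexes inductively by
$$B_P=X_P\cup\bigcup_{P'\in\Pi,\ P'\subsetneq P}W_{P'},\qquad W_P=(B_P)_{hA}.$$
Let $X'$ be the result of attaching all the $W_P$ to $X$. It does not depend on any marking.

If $B_P$ is aspherical, the homotopy sequence of the bundle shows that $W_P$ is aspherical and that $\pi_1B_P\to\pi_1W_P$ is injective. By Step 2 and Lemma \ref{assemble}(b), every marking of $U$ is enveloped by a marking of $X'$. Applying this to the universal cover of $U$, which is contractible, shows that $X'$ is aspherical.

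\emph{Step 4: $X'$ has finite homotopy type.}
If $P$ is a vertex or is empty, let $W_P$ be the base point of $X$. For a subcomplex $M$ of $\bar U$ put $W(M)=\bigcup_{P\subseteq M}W_P$. Every cell of $X$ lies in some $X_P$, so $X'=W(\bar U)$. If $P$ is a maximal simplex of $M$ and $M'$ is obtained by deleting its interior, then
\begin{equation}\label{push}
W(M)=W(M')\cup_{W(\partial P)}W_P .
\end{equation}

We show by induction on the number of simplices of $M$ that both $W(M)$ and $W(M)_{hA}$ have finite homotopy type. Homotopy pushouts preserve this property, and $(-)_{hA}$ preserves pushouts. So by \eqref{push} it is enough to treat a closed simplex $P$. The case of a vertex is clear.

Suppose that $\dim P=j\ge1$. By $(*)$, the complex $B_P$ is obtained from $W(\partial P)$ by attaching one orbit of $j$-cells. Let $A_P$ be the stabilizer of one of them. Then $W_P$ is obtained from $W(\partial P)_{hA}$ by attaching $D^j\times\R^{d+1}/A_P$ along $S^{j-1}\times\R^{d+1}/A_P$. The space $\R^{d+1}/A_P$ is homotopy equivalent to a torus. So $W_P$ has finite homotopy type, by induction.

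Finally, $(W_P)_{hA}$ is the quotient of $B_P\times\R^{d+1}\times\R^{d+1}$ by $A\times A$, where both copies of $A$ act on $B_P$ in the given way. The change of coordinates $(x,y)\mapsto(x+y,y)$ identifies it with $W_P\times\mathbb T$. This completes the induction. We take $Z$ to be a finite complex homotopy equivalent to $X'$.

\emph{Step 5: dimension two.}
When $d=2$ the complex $U$ is two-dimensional, and we choose the $W_P$ differently.

If $P$ is an edge, then $X_P$ is a wedge of countably many circles, which we enumerate effectively. Let $W_P$ be the mapping cylinder of the map to a wedge of two circles $a,b$ which sends the $i$th circle to $b^iab^{-i}$. This map is injective on fundamental groups.

Now let $P$ be a triangle. The induction in Lemma \ref{assemble}(b) shows that $B_P$ is aspherical. It is homotopy equivalent to the complex of a presentation with six generators and one relator for each triangle of $U$ over $P$. These relators form a recursively enumerable set, because $U$ is given explicitly by finite data.

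Sapir \cite{Sapir} proved that a finitely generated group with an aspherical recursive presentation embeds in a group with a finite aspherical presentation. So there is a $\pi_1$-injective map from $B_P$ to a finite aspherical $2$-complex. Let $W_P$ be its mapping cylinder.

Lemma \ref{assemble}(b) applies as in Step 3. By \eqref{push}, the complex $X'$ is obtained, up to homotopy, by gluing finitely many finite $2$-complexes to a finite graph along finite graphs. So it is homotopy equivalent to a finite $2$-complex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Let $Z_d$ be the complex of Proposition \ref{finite}. Apply Proposition \ref{periodic} to $K=\wh K/\Lambda$, and then apply Proposition \ref{finite} to the resulting marking of $U$. The theorem follows because enveloping is transitive.
\end{proof}

\section{Related results and questions}

\subsection{Embedding theorems}
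Leary \cite{Leary18a} constructed uncountably many groups of type $\fp$ as quotients of one group by acyclic normal subgroups. He went on to embed every countable group in a group of type $\fp_2$ \cite{Leary18b}. The idea of attaching a separate finite overgroup along each of finitely many infinite families of cells is due to Brown and Leary \cite{BL}, who used it for polygons. Proposition \ref{finite} carries that idea into all dimensions. The use of the graph $(f,i)$ in Lemma \ref{switch} is modelled on Higman's rope trick. The behaviour of that trick under higher finiteness conditions is studied in \cite{FZ}.

More recently, Bartholdi and Mikhailov \cite{BM} have embedded every countable group in groups of type $\fp_n$ and $\fp_\infty$, and a group of type $\mathrm F_\infty$ containing all finitely presented groups is constructed in \cite{OAI}. The statement for $\fp_n$ also follows from Theorem \ref{universal}, on taking $\wh K$ to be a skeleton of $E\Lambda$. What is needed here in addition is finite dimensionality over $k$. Without it, large finite subgroups are no surprise, as Thompson's groups show.

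Our overgroups are not claimed to be finitely presented. Those of rational dimension two with unbounded torsion cannot be, by \cite{LN01}.

\begin{question}
Is there a finitely presented group of type $\fp$ over $\Q$ with no bound on the orders of its finite subgroups?
\end{question}

\subsection{Poincar\'e duality}
Duality over $\Q$ does not bound torsion either.

\begin{corollary}
There is a closed manifold with a $\Q$-acyclic regular cover whose deck group contains every countable locally finite group. This deck group is a Poincar\'e duality group over $\Q$.
\end{corollary}

\begin{proof}
We use Davis's reflection group trick \cite[Chapter 11]{Davis}. Thicken $Z_2$ to a compact manifold $M$, and choose a flag triangulation of $\partial M$ with vertex set $I$. Let $\wh M$ be the $\Q$-acyclic cover given by Theorem \ref{torsion} for Hall's group, and let $G$ be its deck group. Let $\Gamma$ be the right-angled Coxeter group of the lifted triangulation of $\partial\wh M$.

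The manifold obtained by reflecting $\wh M$ is an increasing union of copies of $\wh M$ glued along discs, so it is $\Q$-acyclic. The group $\Gamma\rtimes G$ acts on it properly and cocompactly. The kernel of the natural map $\Gamma\rtimes G\to(\Z/2)^I$ acts freely, has finite index and contains $G$.
\end{proof}

\subsection{Soluble groups}
Question 4.1 of \cite{K12} asks for a criterion for a soluble group to be of type $\fp_\infty$ over $\F_p$. We have not answered it. Theorem \ref{torsion} does show that, in contrast with the integral case, a bound on torsion cannot come from membership of $\lhf$ alone. Any such bound must use the solubility of the whole group.

\begin{question}
Is there a bound on the orders of the finite subgroups of a soluble group of type $\fp$ over a field? What about elementary amenable groups?
\end{question}

\end{document}
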